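\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\roi}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathfrak M}
\newcommand{\cH}{\mathcal H}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title{The $K$-groups of $p$-adic fields and the singular Gersten conjecture in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
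\maketitle

\begin{abstract}
In the first part we prove that every $K$-group of positive even degree of a $p$-adic field is the direct sum of a finite cyclic group and a uniquely divisible group, and that the $p$-adic regulators on the odd $K$-groups have dense image. This extends the Moore--Merkurjev theorem on $K_2$ to all degrees. More generally, the $K$-groups of a Henselian discrete valuation ring of mixed characteristic with finitely generated residue field contain no copy of $\Q_p/\Z_p$.

In the second part we deduce M.~Morrow's singular analogue of Gersten's conjecture for all reduced rings with finite residue field, and for all completions of finite $\Z$-algebras. His adelic description of $K$-theory thereby becomes unconditional on arithmetic curves.
\end{abstract}

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$, and write $w_i(F)$ for the order of the cyclic group $H^0(F,\Q/\Z(i))$. Theorems of C.~Moore \cite{Moore} and A.~Merkurjev \cite{Merkurjev} say that $K_2(F)$ is the direct sum of the roots of unity of $F$ and a uniquely divisible group. Our main result extends this to every degree:
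\begin{quote}
For $i\ge1$, the group $K_{2i}(F)$ is the direct sum of a cyclic group of order $w_i(F)$ and a uniquely divisible group. For $i\ge2$, the regulator $K_{2i-1}(F)\to H^1(F,\Z_p(i))$ has dense image.
\end{quote}
These are statements about Quillen's groups themselves. Their completions are well understood, through work of J.~Wagoner \cite{Wagoner}, L.~Hesselholt and I.~Madsen \cite{HM03}, and J.~Rognes and C.~Weibel \cite{RW}. However, a copy of $\Z_p$ in $K_{2i+1}(F;\Z_p)$ may come either from $K_{2i+1}(F)$ or from a subgroup $\Q_p/\Z_p$ of $K_{2i}(F)$, and the completion does not distinguish the two. The question is raised in \cite[\S VI.7]{Kbook}; for general $F$ it had, to our knowledge, been settled only for $i=1$. We show that the second alternative never occurs. We also prove the same for every Henselian discretely valued field of mixed characteristic whose residue field is finitely generated.

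The question is the obstacle to a conjecture of M.~Morrow \cite{Mor1} for rings of arithmetic origin. For a one-dimensional Noetherian local ring $(A,\m)$, put $\widehat K_n(A)=\varprojlim_rK_n(A/\m^r)$, and let $\Frac A$ be the product of the localisations of $A$ at its minimal primes. The conjecture reads:
\begin{quote}
When $A$ is complete, no non-zero element of $K_n(A)$ vanishes both in $\widehat K_n(A)$ and in $K_n(\Frac A)$.
\end{quote}
Morrow proved it for reduced rings containing a field \cite{Mor1,Mor2}; see \cite{KM} for variants in higher dimensions. For reduced $p$-adic orders he treated odd $n$ and $n=2$ in \cite{Mor2}, where the remaining degrees are reduced to the torsion in the even $K$-groups. We prove the conjecture in all degrees for reduced rings with finite residue field, and also for the completions of arbitrary finite $\Z$-algebras.

The first part of the paper concerns discrete valuation rings. Section \ref{sec_statements} contains the necessary group theory and the statements.

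Section \ref{sec_genus} treats $p$-adic fields. The required elements of $K_{2i-1}(F)$ come from number fields. For a given number field, the rank of the local regulator is an open problem of Leopoldt type, going back to P.~Schneider \cite{Schneider}. We avoid that problem by constructing a suitable number field. It is a Kummer extension of degree $p$, ramified at primes chosen so that the obstruction already vanishes modulo $p$, and it works for all $i$ at once. The use of auxiliary primes to kill a dual Selmer group is familiar from work of R.~Ramakrishna \cite{Ram} and, in families of twists, of B.~Mazur and K.~Rubin \cite{MR}. In our situation it comes down to genus theory.

Section \ref{sec_deRham} passes to imperfect residue fields. The comparison of $p$-adic $K$-theory with cyclic homology, due to A.~Beilinson \cite{Bei} and B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus \cite{AMMN}, turns the problem into one about closed differential forms. We approximate these by exact and logarithmic forms. The logarithmic forms come from tori, which are handled by the case of $p$-adic fields.

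The second part concerns singular rings. Section \ref{sec_singular} proves the cases of the conjecture mentioned above. For finitely generated residue fields it also proves a relative form of the conjecture, in which $\widehat K_n$ is replaced by the homotopy groups of the homotopy limit. The corresponding absolute form follows in transcendence degree at most one. In higher transcendence degree we obtain it only under a rational lifting hypothesis, and we do not settle Gersten's original conjecture for discrete valuation rings. Section \ref{sec_adeles} gives the consequence for ad\`eles.

The results quoted from $K$-theory are stated in the appendix, and are referred to as (A1)--(A6).

\part*{Part I: Discrete valuation rings}

\section{Divisible torsion in $K$-groups}\label{sec_statements}
Rings are commutative. For an abelian group $G$ we write
\[T_pG=\Hom(\Q_p/\Z_p,G),\qquad G^\wedge=\Ext(\Q_p/\Z_p,G).\]
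Thus $T_pG=0$ if and only if $G$ contains no copy of $\Q_p/\Z_p$. The functor $G\mapsto G^\wedge$ is right exact and kills $p$-divisible groups. The homotopy groups of the $p$-completed $K$-theory spectrum lie in natural exact sequences
\begin{equation}\label{eq_uct}
0\to K_n(R)^\wedge\to K_n(R;\Z_p)\to T_pK_{n-1}(R)\to0,
\end{equation}
and the same holds for relative groups.

By a \emph{lattice} we mean a torsion-free, $p$-adically separated abelian group, of any rank. The group $T_pG$ is always a lattice. An \emph{isogeny} is a homomorphism whose kernel and cokernel have bounded exponent.

\begin{lemma}\label{lem_groups}
\begin{enumerate}
\item[(i)] A homomorphism whose kernel has bounded exponent is injective on $T_p$. The vanishing of $T_p$ is invariant under isogeny.
\item[(ii)] If $T_pG=0$, then the $p$-primary torsion of $G$ embeds into $G^\wedge$.
\item[(iii)] If $T_\ell G=0$ for all primes $\ell$, then the kernel and cokernel of $G\to\Ext(\Q/\Z,G)$ are uniquely divisible.
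\end{enumerate}
\end{lemma}
\begin{proof}
The functor $T_p$ is left exact and kills groups of bounded exponent, and an isogeny admits an isogeny in the opposite direction. This gives (i). For (ii) and (iii), apply $\Ext^*(-,G)$ to the inclusions $\Z\subset\Z[1/p]$ and $\Z\subset\Q$.
\end{proof}

Here is the main theorem.

\begin{theorem}\label{thm_padic}
Let $F$ be a finite extension of $\Q_p$. Then $T_pK_n(F)=0$ and $T_pK_n(\roi_F)=0$ for all $n\ge0$.
\end{theorem}
\begin{proof}
See section \ref{sec_genus}.
\end{proof}

\begin{corollary}\label{cor_structure}
Let $F/\Q_p$ have finite degree $d$.
\begin{enumerate}
\item[(i)] For $i\ge1$, the group $K_{2i}(F)$ is the direct sum of $\Z/w_i(F)$ and a uniquely divisible group.
\item[(ii)] For $i\ge2$, the map $K_{2i-1}(F)\to H^1(F,\widehat\Z(i))\cong\Z/w_i(F)\oplus\Z_p^d$ has uniquely divisible kernel and cokernel. In particular its image is dense, and
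\[K_{2i-1}(F)/m\cong H^1(F,\widehat\Z(i))/m\qquad\text{for all }m\ge1.\]
\end{enumerate}
\end{corollary}
\begin{proof}
For $\ell\ne p$ and $n\ge1$, the torsion-free group $T_\ell K_n(F)$ is a quotient of $K_{n+1}(F;\Z_\ell)$, which is finite by (A1). Together with the theorem, this shows that $T_\ell K_n(F)=0$ for all $\ell$ and $n$. Hence $K_n(F;\widehat\Z)=\Ext(\Q/\Z,K_n(F))$. Now apply lemma \ref{lem_groups}(iii) and (A1). In (i) the cokernel is both finite and divisible, hence zero, and the divisible kernel is a direct summand.
\end{proof}

Call a field of characteristic $p$ \emph{of arithmetic type} if it is a separable algebraic extension of a finitely generated field. This class is closed under finite extensions.

\begin{theorem}\label{thm_dvr}
Let $(V,\m)$ be a Henselian discrete valuation ring of characteristic zero, whose residue field has characteristic $p$ and is of arithmetic type. Then, for all $n\ge0$,
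\[T_pK_n(V,\m)=T_pK_n(V)=T_pK_n(\Frac V)=0.\]
\end{theorem}
\begin{proof}
See section \ref{sec_deRham}.
\end{proof}

Some hypothesis on the residue field is necessary; see remark \ref{rem_perfect}.

\section{Calculations in genus theory and proof of theorem \ref{thm_padic}}\label{sec_genus}
Let $E$ be a number field containing $\mu_{2p}$. It is totally imaginary, and its $p$-adic cyclotomic character $\kappa$ is congruent to $1$ modulo $2p$. We fix a primitive $p$th root of unity. This identifies $H^1(K,\F_p)$ with $K^\times/p$ when $K$ is $E$ or one of its completions, and makes the Hilbert symbols $\F_p$-valued. We write these groups additively.

For a finite set $S$ of finite places containing the set $S_p$ of places above $p$, let $G_S$ be the Galois group of the maximal extension of $E$ unramified outside $S$. We use Poitou--Tate duality in the following form \cite[\S8.6]{NSW}, \cite[\S1.7]{Rubin}. If $M$ is a finite-dimensional continuous representation of $G_S$, over $\F_p$ or over a finite extension of $\Q_p$, then the images of
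\[H^1(G_S,M)\to\bigoplus_{u\in S}H^1(E_u,M)\quad\text{and}\quad H^1(G_S,M^\vee(1))\to\bigoplus_{u\in S}H^1(E_u,M^\vee(1))\]
are exact annihilators of one another.

Fix a place $v\in S_p$, and assume that
\begin{equation}\label{eq_degree}
[E:\Q]>2[E_v:\Q_p].
\end{equation}
Put $L_v=H^1(E_v,\F_p)$. For the other $u\in S_p$, let $L_u\subset H^1(E_u,\F_p)$ be the line of characters factoring through the cyclotomic $\Z_p$-extension of $E_u$.

\begin{proposition}\label{prop_genus}
There exist primes $\ell_0,\dots,\ell_m$ of $E$ not above $p$ and, for $S=S_p\cup\{\ell_0,\dots,\ell_m\}$, a class $a\in H^1(G_S,\F_p)$ with the following properties.
\begin{enumerate}
\item[(i)] The class $a$ is trivial at every place of $S_p$ and ramified at every $\ell_j$.
\item[(ii)] Let $b\in H^1(G_S,\F_p)$ lie in $L_u$ for every $u\in S_p$, and be locally a multiple of $a$ at every $\ell_j$. Then $b$ is a multiple of $a$.
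\end{enumerate}
\end{proposition}
\begin{proof}
Put $X=H^1(G_{S_p},\F_p)$, $H=\bigoplus_{u\in S_p}H^1(E_u,\F_p)$ and $L=\bigoplus_{u\in S_p}L_u$. Let $U,B\subseteq X$ be the preimages of $L$ and $L^\perp$. The image $\overline X\subseteq H$ is its own annihilator, so $\overline X\cap L^\perp=(\overline X+L)^\perp$. Since $\dim H^1(E_u,\F_p)=[E_u:\Q_p]+2$, we obtain
\[\dim B-\dim U=\tfrac12\dim H-\dim L=\tfrac12[E:\Q]-[E_v:\Q_p]-1\ge0.\]

Let $m=\dim U$, and choose a subspace $B'\subseteq B$ of dimension $m$. Two subspaces of equal dimension have a common complement. Hence there are linear forms $\phi_1,\dots,\phi_m$ on $X$ which restrict to a basis of $U^\vee$ and also to a basis of $B'^\vee$. Put $\phi_0=-(\phi_1+\dots+\phi_m)$. By Chebotarev's theorem there are distinct primes $\ell_0,\dots,\ell_m$, not above $p$, such that $\phi_j$ is evaluation at the Frobenius of $\ell_j$. With a suitable uniform sign convention, the Hilbert symbol of $x\in X$ with $z\in E_{\ell_j}^\times$ is then $\operatorname{ord}_{\ell_j}(z)\phi_j(x)$.

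Inside $\bigoplus_{u\in S}H^1(E_u,\F_p)$, let $I$ be the image of $H^1(G_S,\F_p)$, and let $J$ be the sum of the unramified lines at the $\ell_j$. Each such line is its own annihilator, so $(I+J)^\perp=I\cap J^\perp$ is the image of $X$. Consider the vector which is zero at $S_p$ and is the class of a uniformiser at each $\ell_j$. It is orthogonal to the image of $X$, because $\sum_j\phi_j=0$. It therefore lies in $I+J$. This gives a class $a$ which is trivial at $S_p$ and has valuation $1\in\F_p$ at each $\ell_j$, proving (i).

Let $b$ be as in (ii), and let $e_j\in\F_p$ be its valuation at $\ell_j$. Apply Hilbert reciprocity to $b$ and an element $x\in B$. The total contribution of $S_p$ is zero, so
\[\sum_{j=1}^m(e_j-e_0)\phi_j(x)=0.\]
As $\phi_1,\dots,\phi_m$ are independent on $B$, all the $e_j$ are equal. Therefore $b'=b-e_0a$ belongs to $U$. At each $\ell_j$ the class $b'$ is an unramified multiple of $a$, hence zero. So $\phi_j(b')=0$ for all $j$, which forces $b'=0$.
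\end{proof}

Let $\Lambda=\Z_p[\zeta]$, where $\zeta$ is a primitive $p$th root of unity, and let $\lambda=\zeta-1$. Notice that $\lambda^2$ divides $2p$.

\begin{lemma}\label{lem_torsion}
Let $\Gamma$ be a profinite group and $\omega:\Gamma\to1+\lambda\Lambda$ a non-trivial continuous character. Let $e$ be maximal such that $\omega\equiv1\bmod\lambda^e$. Then the torsion of $H^1(\Gamma,\Lambda(\omega))$ maps onto the line in $H^1(\Gamma,\F_p)$ spanned by $(\omega-1)/\lambda^e\bmod\lambda$.
\end{lemma}
\begin{proof}
The torsion is the image of $H^0(\Gamma,\Lambda(\omega)\otimes\Q_p/\Z_p)=\lambda^{-e}\Lambda/\Lambda$ under the boundary map. The boundary of $\lambda^{-e}$ is the cocycle $(\omega-1)/\lambda^e$.
\end{proof}

\begin{theorem}\label{thm_global}
Let $E'/E$ be the cyclic extension of degree $p$ defined by the class $a$ of proposition \ref{prop_genus}, and let $G_S'\subset G_S$ be the corresponding subgroup. Since $v$ splits in $E'$, we may embed $E'$ into $E_v$ over $E$. Then
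\[H^1(G_S',\Q_p(i))\to H^1(E_v,\Q_p(i))\]
is surjective for every $i\ge2$.
\end{theorem}
\begin{proof}
Define $\chi:G_S\to\Lambda^\times$ by $\chi(g)=\zeta^{a(g)}$, and put $M=\Lambda(\chi\kappa^i)[1/p]$. The restriction of $M$ to $G_S'$ is $\Q_p(i)\otimes_{\Z_p}\Lambda$. So it is enough to show that $H^1(G_S,M)\to H^1(E_v,M)$ is surjective.

Suppose that it is not. We have $M^\vee(1)=\Lambda(\omega)[1/p]$, where $\omega=\chi^{-1}\kappa^{1-i}$. By duality, some non-zero class $y\in H^1(G_S,M^\vee(1))$ vanishes at every place of $S\setminus\{v\}$. The $\Lambda$-module $Y=H^1(G_S,\Lambda(\omega))$ is finitely generated. After scaling, we may thus represent $y$ by an element of $Y$ which does not lie in $\lambda Y+Y_{\rm tors}$. Its localisations at $S\setminus\{v\}$ are torsion. Let $b\in H^1(G_S,\F_p)$ be its reduction modulo $\lambda$.

We apply lemma \ref{lem_torsion} three times. At $u\in S_p\setminus\{v\}$, the character $\omega$ equals $\kappa^{1-i}$, which is non-trivial and factors through the cyclotomic $\Z_p$-extension. Hence $b$ lies in $L_u$ there. Next,
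\[\omega\equiv\chi^{-1}\equiv1-a\lambda\pmod{\lambda^2},\]
and $a$ is non-zero at $\ell_j$. Hence $b$ is locally a multiple of $a$ at $\ell_j$. By proposition \ref{prop_genus}(ii), $b$ is globally a multiple of $a$.

Finally, the same congruence shows that $a$ is the reduction of an element of $Y_{\rm tors}$. The kernel of reduction is $\lambda Y$, so $y\in\lambda Y+Y_{\rm tors}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_padic}]
The map $K_n(\roi_F)\to K_n(F)$ has finite kernel, by localisation, so we need only consider $F$. The case $n=0$ is trivial. If $n$ is odd, then the lattice $T_pK_n(F)$ is a quotient of the finite group $K_{n+1}(F;\Z_p)$, so it vanishes.

Let $n=2i-2$ with $i\ge2$. By transfer and lemma \ref{lem_groups}(i) we may enlarge $F$, so assume that $\mu_{2p}\subset F$. By Krasner's lemma, $F$ is a completion of a number field containing $\mu_{2p}$. Passing to a cubic extension in which the relevant place splits, we obtain a pair $(E,v)$ which satisfies \eqref{eq_degree} and has $E_v=F$.

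Let $R\subset F$ be the ring of $S$-integers of the field $E'$ of theorem \ref{thm_global}. By that theorem and (A1), the map $K_{2i-1}(R;\Z_p)\to K_{2i-1}(F;\Z_p)$ has finite cokernel. By \eqref{eq_uct}, so does $T_pK_n(R)\to T_pK_n(F)$. But $K_n(R)$ is finitely generated, so $T_pK_n(R)=0$. Thus the lattice $T_pK_n(F)$ is finite, hence zero.
\end{proof}

\section{Calculations in de Rham cohomology and proof of theorem \ref{thm_dvr}}\label{sec_deRham}
Fix a finite extension $F$ of $\Q_p$, with ring of integers $\roi$, uniformiser $\pi$ and residue field $\F_q$. The symbol $\roi'$ always denotes a finite unramified extension of $\roi$. We abbreviate $K_n(R,pR)$ to $K_n(R,p)$.

\subsection{Comparison with differential forms}
Call a $p$-adically complete, flat $\roi$-algebra $R$ \emph{admissible} if $R/\pi$ is a filtered colimit of smooth $\F_q$-algebras and $\Omega^1_{R/\pi}$ is free of finite rank. Let $\Omega_R^\bullet$ be the $p$-adically completed de Rham complex of $R$ over $\roi$, and put
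\[\cH_n(R)=\Omega_R^{n-1}/d\Omega_R^{n-2}\ \oplus\ H^{n-3}(\Omega_R^\bullet)\ \oplus\ H^{n-5}(\Omega_R^\bullet)\ \oplus\cdots.\]
An element of $\cH_n(R)[1/p]$ is called \emph{closed} if its first component is killed by $d$.

\begin{lemma}\label{lem_theta}
For admissible $R$ and $n\ge1$ there is a natural isomorphism
\[\theta:\cH_n(R)[1/p]\xrightarrow{\ \sim\ }K_n(R,p;\Z_p)[1/p].\]
For each $R$ there is an $N$ such that $p^N\theta$ carries the image of $\cH_n(R)$ into the image of $K_n(R,p;\Z_p)$.
\end{lemma}
\begin{proof}
By (A6) it suffices to compare $\cH_n(R)$ with $HC_{n-1}(R;\Z_p)$. The usual formula
\[a_0\otimes\dots\otimes a_j\mapsto\tfrac1{j!}\,a_0\,da_1\wedge\dots\wedge da_j\]
defines a natural map of mixed complexes from the Hochschild complex of $R$ over $\Z$ to $(\Omega_R^\bullet[1/p],0,d)$. Its denominators are bounded, since $\Omega_R^j=0$ for large $j$. After multiplication by an integer it therefore takes values in $\Omega_R^\bullet$ and extends to the $p$-completion.

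The completed cotangent complex of $R$ over $\Z$ is an extension of $\Omega^1_R$ by $R\otimes_\roi\Omega^1_{\roi/\Z_p}$, which is killed by a power of $p$. The Hochschild--Kostant--Rosenberg filtration then shows that our map is an isogeny $HH_j(R;\Z_p)\to\Omega_R^j$ for every $j$. By Connes' exact sequence and induction, it is an isogeny on every cyclic homology group.
\end{proof}

Consequently, if $h$ is a homomorphism from $K_n(R,p;\Z_p)$ to a lattice $T$, then $h\theta$ maps $\cH_n(R)$ into the lattice $p^{-N}T$. We will combine this with the following observation:
\begin{quote}
($\dagger$) Let $Z_0\subseteq Z$ be abelian groups such that $Z=Z_0+pZ$. A homomorphism from $Z$ to a lattice which kills $Z_0$ is zero.
\end{quote}

\subsection{Tori}
Consider the $p$-adically completed algebras $\roi'\langle x_1^{\pm1},\dots,x_b^{\pm1}\rangle$ and $\roi'\langle y,x_1^{\pm1},\dots,x_b^{\pm1}\rangle$. A form on either of them is a convergent sum of components which are homogeneous in each variable. Its \emph{constant part} is the component of multidegree zero. This is an $\roi'$-linear combination of the forms $\dlog x_J=\bigwedge_{j\in J}\dlog x_j$.

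\begin{lemma}\label{lem_constant}
For either of these rings $R$, every homomorphism from $H^j(\Omega_R^\bullet)$ to a lattice factors through the projection to the constant part.
\end{lemma}
\begin{proof}
Let $Z$ be the group of closed $j$-forms with zero constant part, and let $Z_0\subseteq Z$ consist of those with finitely many homogeneous components. Then $Z=Z_0+pZ$. By Cartan's formula for the Euler vector fields, every element of $Z_0$ has a non-zero integer multiple which is exact. Now apply ($\dagger$).
\end{proof}

\begin{lemma}\label{lem_torus}
Let $R=\roi'\langle x_1^{\pm1},\dots,x_b^{\pm1}\rangle$ and $n>b$. Then $T_pK_{n-1}(R,p)=0$.
\end{lemma}
\begin{proof}
Each group $K_j(R/\pi)$ is finitely generated, and is finite for $j>b$. It is isogenous to $K_j(R/p)$ by (A3). Hence $K_n(R,p;\Z_p)\to K_n(R;\Z_p)$ is an isogeny, and $K_{n-1}(R,p)\to K_{n-1}(R)$ has kernel of bounded exponent. So it is enough to prove that $T_pK_{n-1}(R)=0$.

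Let $R_0=\roi'[x_1^{\pm1},\dots,x_b^{\pm1}]$. By the fundamental theorem,
\[P:=K_n(R_0;\Z_p)=\bigoplus_{J\subseteq\{1,\dots,b\}}K_{n-|J|}(\roi';\Z_p).\]
The fundamental theorem for $TC$ exhibits $\bigoplus_JTC_{n-|J|}(\roi';\Z_p)$ as a direct summand of $TC_n(R_0;\Z_p)=TC_n(R;\Z_p)$, compatibly with the trace map. By (A1), the trace identifies $P$ with this summand. Hence $P\to K_n(R;\Z_p)$ has a retraction.

Theorem \ref{thm_padic} and the fundamental theorem give $T_pK_{n-1}(R_0)=0$. So the image of $P$ vanishes in $T_pK_{n-1}(R)$, and the retraction and \eqref{eq_uct} together define a surjection onto a lattice
\[K_n(R;\Z_p)\to P/P_{\rm tors}\ \oplus\ T_pK_{n-1}(R).\]
Since $n>b$, all of $\cH_n(R)$ is closed. By lemmas \ref{lem_theta} and \ref{lem_constant}, the target is spanned, after inverting $p$, by the image of the constant part of $\cH_n(R)$. The constant part is a free $\Z_p$-module of rank
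\[[\roi':\Z_p]\cdot\#\{J:n-|J|\text{ is odd}\},\]
and the map from it is $\Z_p$-linear because it takes values in a $p$-adically separated $\Z_p$-module. By (A1), this rank is already the rank of $P$. Therefore $T_pK_{n-1}(R)=0$.
\end{proof}

The forms which are not closed are accounted for by symbols.

\begin{lemma}\label{lem_symbol}
Let $R=\roi\langle y,x_1^{\pm1},\dots,x_{n-1}^{\pm1}\rangle$, and put
\[\sigma=\{\exp(p^2y),x_1,\dots,x_{n-1}\}\in K_n(R,p),\qquad\xi=\dlog x_1\wedge\dots\wedge\dlog x_{n-1}.\]
There exists $c\in F^\times$ such that $\theta^{-1}(\sigma)-c\,y\,\xi$ is closed.
\end{lemma}
\begin{proof}
The differential of the first component of $\theta^{-1}(\sigma)$ has the form $g\,dy\wedge\xi$, where $g\in R[1/p]$. Choose a prime $\ell\ne p$. Each of the substitutions $y\mapsto\ell y$ and $x_j\mapsto x_j^\ell$ multiplies both $\sigma$ and $dy\wedge\xi$ by $\ell$. By naturality each of them fixes $g$. So $g$ is a constant $c\in F$, and $\theta^{-1}(\sigma)-c\,y\,\xi$ is closed.

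Suppose that $c=0$. Let $h:K_n(R,p;\Z_p)\to\Omega^n_R$ be induced by the Dennis trace. Its target is a lattice, and $h(\sigma)$ is a non-zero multiple of $dy\wedge\xi$. By lemma \ref{lem_constant} we have $h(\sigma)=h\theta(\omega_0)$, where $\omega_0$ is the constant part of $\theta^{-1}(\sigma)$. The substitution $y\mapsto0$ fixes $\omega_0$ and kills $\Omega_R^n$. Hence $h\theta(\omega_0)=0$, a contradiction.
\end{proof}

\subsection{Closed forms on a Cohen ring}
Let $k\supseteq\F_q$ be a field of arithmetic type. Let $C$ be its Cohen ring, and let $\Omega_C^\bullet$ be the completed de Rham complex of $C$. For a finite field $\F\supseteq\F_q$, write $C_\F$ for the unramified extension of $C$ with residue field the compositum $k\F$.

Say that $\omega\in\Omega_C^b$ is \emph{potentially logarithmic} if, over some $C_\F$, it is a $W(\F)$-linear combination of forms $\dlog f_1\wedge\dots\wedge\dlog f_b$ with $f_j\in C_\F^\times$. The next lemma is a lifted version of M.~Raynaud's description of the forms to which the Cartier operator can be applied indefinitely \cite[0.2.5]{Illusie}.

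\begin{lemma}\label{lem_closed}
Every closed form $\omega\in\Omega^b_C$ can be written as $\omega_0+p\omega_1$, with $\omega_0$ and $\omega_1$ closed, in such a way that some $p^N\omega_0$ is the sum of an exact form and a potentially logarithmic form.
\end{lemma}
\begin{proof}
Choose a finitely generated subfield over which $k$ is separable algebraic, and lift a $p$-basis of it to $x_1,\dots,x_e\in C$. It is also a $p$-basis of $k$. Let $\varphi$ be the Frobenius lift on $C$ with $\varphi(x_j)=x_j^p$, and let $\Phi=p^{-j}\varphi$ on $\Omega_C^j$. Then
\[\Omega_C^\bullet=\bigoplus_{\alpha\in\{0,\dots,p-1\}^e}x^\alpha\Phi(\Omega_C^\bullet),\qquad d(x^\alpha\Phi\eta)=x^\alpha\Phi\Big(\sum_j\alpha_j\dlog x_j\wedge\eta+p\,d\eta\Big).\]
The summands with $\alpha\ne0$ are acyclic modulo $p$, hence acyclic. Define $\psi$ by letting $\Phi(\psi\omega)$ be the component of $\omega$ with $\alpha=0$. If $\omega$ is closed, then $\psi\omega$ is closed and $\omega-\Phi\psi\omega$ is exact. Iterating, we obtain for every $m$ an expression
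\begin{equation}\label{eq_iterate}
\omega=\Phi^m\psi^m\omega+\sum_{j<m}\Phi^j(d\eta_j).
\end{equation}
Each term of the sum becomes exact on multiplication by $p^{jb}$.

Modulo $p$, the map $\psi$ is the Cartier operator on closed forms. It acts on the coefficients of the $\dlog x_J$ by an additive map $\overline\psi:k\to k$ satisfying $\overline\psi(f^pg)=f\overline\psi(g)$. We claim that every $g\in k$ has finite orbit under $\overline\psi$. Indeed, $g$ lies in a finitely generated subfield with the same $p$-basis, and this subfield is stable under $\overline\psi$. Let $Y$ be a normal projective model of it over $\F_p$. The Frobenius of $Y$ is finite, so $\overline\psi(\roi_Y)\subseteq\roi_Y(D)$ for all sufficiently large effective divisors $D$. Then $\overline\psi$ maps the finite set $H^0(Y,\roi_Y(pD))$ into its subset $H^0(Y,\roi_Y(2D))$. For large $D$ this finite set contains $g$, which proves the claim.

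We may therefore choose $m$ and $f$ so that $\nu=\psi^m\omega\bmod p$ is fixed by $\overline\psi{}^f$, and so that $\F=\F_{p^f}$ contains $\F_q$. For $c\in\F$, the form
\[\nu_c=\sum_{j=0}^{f-1}c^{p^{-j}}\,\overline\psi{}^j\nu\ \in\Omega^b_{k\F}\]
is closed and fixed by the Cartier operator. By (A5) it is a sum of logarithmic forms. By independence of characters, $\nu$ is an $\F$-linear combination of the $\nu_c$. Hence $\nu$ lifts to a $W(\F)$-linear combination $\nu'$ of logarithmic forms on $C_\F$.

The Galois group of $C_\F/C$ acts faithfully on $W(\F)$, so some $u\in W(\F)$ has $\Tr_{C_\F/C}(u)=1$. Then $\widetilde\nu=\Tr_{C_\F/C}(u\nu')\in\Omega^b_C$ is a potentially logarithmic lift of $\nu$. Thus $\psi^m\omega=\widetilde\nu+p\omega'$, with $\omega'$ closed. Since $\varphi$ extends to $C_\F$ and preserves $W(\F)$, the form $p^{mb}\Phi^m\widetilde\nu=\varphi^m\widetilde\nu$ is again potentially logarithmic. By \eqref{eq_iterate} we may take $\omega_1=\Phi^m\omega'$.
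\end{proof}

\begin{proof}[Proof of theorem \ref{thm_dvr}]
We begin with the relative groups. By (A3), $K_*(V,p)\to K_*(V,\m)$ is an isogeny in each degree. So we must show that $T_pK_{n-1}(V,p)=0$ for $n\ge1$.

The ring $V$ is excellent. By the approximation argument of \cite[\S2]{Mor1}, which applies to any functor commuting with filtered colimits, $K_*(V,p)$ embeds into $K_*(\widehat V,p)$. We may therefore assume that $V$ is complete. By transfer and lemma \ref{lem_groups}(i), we may also replace $V$ by a finite extension.

The largest perfect subfield of the residue field is algebraic over $\F_p$. So H.~Epp's theorem \cite{Epp} provides a finite extension $F/\Q_p$ whose uniformiser remains a uniformiser in the compositum of $F$ and $\Frac V$. This reduces us to the case $V=C\otimes_{W(\F_q)}\roi$, where $C$ is the Cohen ring of a field $k$ of arithmetic type. Now $V$ is admissible.

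For admissible $R$, let
\[\rho:\cH_n(R)[1/p]\to T_pK_{n-1}(R,p)[1/p]\]
be the natural surjection given by $\theta$ and \eqref{eq_uct}. We have to prove that $\rho=0$ for $R=V$.

Fix $b\le n-1$ with $b\equiv n-1\bmod2$. Let $V'=C_\F\otimes_{W(\F_q)}\roi$ and $\roi'=W(\F)\otimes_{W(\F_q)}\roi$. A form $c\dlog f_1\wedge\dots\wedge\dlog f_b$ on $V'$, with $c\in\roi'$, is pulled back from $\roi'\langle x_1^{\pm1},\dots,x_b^{\pm1}\rangle$. It is therefore killed by $\rho$, by lemma \ref{lem_torus}. Since $T_pK_{n-1}(V,p)$ embeds into $T_pK_{n-1}(V',p)$, the map $\rho$ for $V$ kills all $\roi$-multiples of potentially logarithmic $b$-forms.

The closed forms on $V$ are the $\roi$-linear combinations of closed forms on $C$, and $\rho$ maps them into a lattice. By lemma \ref{lem_closed} and ($\dagger$), $\rho$ kills all closed $b$-forms. Varying $b$, it kills every closed element of $\cH_n(V)[1/p]$.

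Next let $z\in V$ and $f_1,\dots,f_{n-1}\in V^\times$. Pull back lemma \ref{lem_symbol} along $y\mapsto z$, $x_j\mapsto f_j$. The symbol $\sigma$ comes from the uncompleted $K$-group, so it vanishes in $T_pK_{n-1}(V,p)$. Hence $\rho$ kills $cz\dlog f_1\wedge\dots\wedge\dlog f_{n-1}$. Such forms span $\Omega_V^{n-1}[1/p]$ over $\Z[1/p]$. So $\rho=0$, as required.

Finally we deduce the absolute statements, for any $V$ as in the theorem. Let $k$ be the residue field and $L=\Frac V$. By (A5), $K_j(k;\Z_p)=K_j(k)^\wedge$, and $K_j(k)$ is $p$-divisible modulo symbols. Symbols lift, so the reduction and boundary maps
\[K_{n+1}(V)^\wedge\to K_{n+1}(k;\Z_p),\qquad K_{n+1}(L)^\wedge\to K_n(k;\Z_p)\]
are surjective. The relative and localisation sequences, together with \eqref{eq_uct}, now show that both maps $T_pK_n(V,\m)\to T_pK_n(V)\to T_pK_n(L)$ are surjective.
\end{proof}

\begin{remark}\label{rem_perfect}
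The theorem fails for $V=W(k)$ when $k$ is the perfection of $\F_p(t)$. Put $L=\Frac V$. By lemma \ref{lem_theta} and (A5), the group $K_3(L;\Z_p)[1/p]\cong V[1/p]$ is infinite-dimensional. On the other hand, $K_3^M(L)/p=0$ because $L$ has $p$-cohomological dimension at most two. Moreover $K_3^{\rm ind}/p$ of a field depends only on its subfield of algebraic numbers \cite{Levine,MS}, and this subfield is the same for $L$ as for $\Q_p$. So $K_3(L)/p$ is finite, and \eqref{eq_uct} gives $T_pK_2(L)\ne0$.
\end{remark}

\part*{Part II: Singular rings and global theory}

\section{The singular analogue of Gersten's conjecture}\label{sec_singular}
In this section $(A,\m)$ is a one-dimensional, complete, Noetherian local ring whose residue field $k$ has characteristic $p$. As in \cite{Mor2}, we use pro-excision to compare $A$ with simpler rings.

\subsection{Finite residue fields}

\begin{theorem}\label{thm_finite}
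Suppose that $k$ is finite, and that
\begin{enumerate}
\item[(i)] $A$ is reduced at those minimal primes which contain $p$;
\item[(ii)] $A[1/p]$ is a direct factor of $R\otimes_\Q\Q_p$ for some finite $\Q$-algebra $R$.
\end{enumerate}
Then, for every $n\ge0$, the map
\[K_n(A)\to K_n(A/\m^r)\oplus K_n(\Frac A)\]
is injective for $r\gg0$. In particular $A$ satisfies Morrow's conjecture. If $n\ge2$, then the torsion subgroup of $K_n(A)$ is finite.
\end{theorem}

Every reduced ring with finite residue field satisfies (i) and (ii), since every $p$-adic field is a completion of a number field. So does every one-dimensional completed local ring of a finite $\Z$-algebra.

\begin{proof}
The case $n=0$ is trivial, and the case $n=1$ holds because $A\to\Frac A$ has finite kernel. Let $n\ge2$. We first prove the following assertion:
\begin{quote}
($*$) The torsion subgroup of $K_n(A)$ is finite, and it contains the kernel of $K_n(A)\to K_n(\Frac A)$.
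\end{quote}

Consider a map $A_1\to A_2$ of complete, one-dimensional, semi-local Noetherian rings with finite residue fields. Suppose that it is either surjective with finite kernel, or injective with finite cokernel. Then $\Frac A_1=\Frac A_2$, and some ideal $I$ of finite index in $A_1$ maps isomorphically onto an ideal of $A_2$. By (A4), each homotopy group of the fibre of $K(A_1)\to K(A_2)$ embeds, for large $r$, into the corresponding group for $A_1/I^r\to A_2/I^r$. Finite rings have finite $K$-groups in positive degrees \cite[\S4]{Mor1}. So $K_n(A_1)\to K_n(A_2)$ has finite kernel and cokernel, and ($*$) holds for $A_1$ if and only if it holds for $A_2$.

We may thus replace $A$ by its image in $\Frac A$, and then by any subring of $\Frac A$ commensurable with that image. Choosing coefficient fields in $R$, we find an order $A_0=\roi_0\oplus N_0$ in $R$, where $\roi_0$ is a product of rings of integers of number fields and $N_0$ is a nilpotent ideal. It remains to check ($*$) for the rings $\F_q[[t]]$ and for the local factors of $A_0\otimes\Z_p$.

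For $\F_q[[t]]$ there is no $p$-torsion, by (A5), and the prime-to-$p$ torsion is finite, by (A2). The kernel in ($*$) is finite by localisation.

A local factor of $A_0\otimes\Z_p$ has the form $A=\roi_F\oplus N$, with $N$ nilpotent, so that $K_n(A)=K_n(\roi_F)\oplus K_n(A,N)$. The first summand is dealt with by localisation and corollary \ref{cor_structure}. By (A3), the second is rationally the corresponding summand of $K_n(A[1/p])$. By (A2) it has no prime-to-$p$ torsion. We must show that its $p$-primary torsion is finite.

The groups $K_*(A_0)$ are finitely generated. Indeed, $GL_j(A_0)$ is an extension of the arithmetic group $GL_j(\roi_0)$ by a finitely generated nilpotent group, so its homology is finitely generated in each degree. Homological stability and Serre's theorem, applied to the $H$-space $BGL(A_0)^+$, give the claim. By (A3), the map
\[K_*(A_0,N_0;\Z_p)\to K_*(A,N;\Z_p)\]
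is the projection onto a direct factor. Hence $K_n(A,N;\Z_p)$ is a finitely generated $\Z_p$-module, and $T_pK_n(A,N)$ is a quotient of $T_pK_n(A_0,N_0)=0$. Lemma \ref{lem_groups}(ii) now shows that the $p$-primary torsion of $K_n(A,N)$ is finite. This proves ($*$).

Return to the original ring $A$. By (A2) and the finiteness of the groups $K_j(A/\m^r)$ for $j\ge1$, we have $K_n(A;\widehat\Z)=\widehat K_n(A)$. By ($*$) and lemma \ref{lem_groups}(iii), the kernel of $K_n(A)\to\widehat K_n(A)$ is torsion-free. So the finite torsion subgroup of $K_n(A)$ embeds into $K_n(A/\m^r)$ for $r\gg0$. Together with ($*$), this gives the required injectivity.
\end{proof}

\subsection{Residue fields of arithmetic type}
Put $K^\tp(A)=\holim_rK(A/\m^r)$ and $K^\tp(A,\m)=\holim_rK(A/\m^r,\m/\m^r)$, and similarly for semi-local rings. Replacing $\widehat K_n$ by $K_n^\tp$ gives the weaker, homotopy-theoretic form of the conjecture considered in \cite[\S2]{Mor1}. The two forms agree when $k$ is finite. The next theorem is a version of the main exact sequence of \cite{Mor2} which does not require $A$ to contain a field.

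\begin{theorem}\label{thm_relative}
Suppose that $A$ is reduced and that $k$ is of arithmetic type. Let $B$ be the normalisation of $A$, with Jacobson radical $\M$. Then, for all $n\ge1$, there is a short exact sequence
\[0\to K_n(A,\m)\to K_n^\tp(A,\m)\oplus K_n(B,\M)\to K_n^\tp(B,\M)\to0.\]
\end{theorem}
\begin{proof}
By (A3) the spectra $K(A/\m^r,\m/\m^r)$ are $p$-complete, and hence so is their homotopy limit. By (A2), $K^\tp(A,\m)$ is therefore the $p$-completion of $K(A,\m)$. The same holds for $B$.

Choose an $\m$-primary ideal $I\subseteq A$ which is also an ideal of $B$. By (A4), each homotopy group of the fibre of $K(A,\m)\to K(B,\M)$ embeds, for large $r$, into the corresponding group for $K(A/I^r,\m/I^r)\to K(B/I^r,\M/I^r)$. By (A3) it is killed by a power of $p$. This fibre is thus unchanged by $p$-completion, which yields a long exact Mayer--Vietoris sequence with the displayed terms. It also follows that the kernel of $K_n(A,\m)\to K_n(B,\M)$ is killed by a power of $p$.

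The ring $B$ is a product of complete discrete valuation rings. We have $T_pK_n(B,\M)=0$, by theorem \ref{thm_dvr} for the factors of characteristic zero and by (A5) for the others. Lemma \ref{lem_groups}(i) gives $T_pK_n(A,\m)=0$. By lemma \ref{lem_groups}(ii), the $p$-primary torsion of $K_n(A,\m)$ embeds into $K_n^\tp(A,\m)$. So the first map of the sequence is injective for all $n\ge0$, and the long exact sequence breaks up.
\end{proof}

\begin{corollary}\label{cor_top}
In the situation of theorem \ref{thm_relative}, suppose that $K_j(B)\otimes\Q\to K_j(B/\M)\otimes\Q$ is surjective for all $j$. This holds if $k$ has transcendence degree at most one. Then
\[K_n(A)\to K_n^\tp(A)\oplus K_n(\Frac A)\]
is injective for all $n\ge0$.
\end{corollary}
\begin{proof}
In transcendence degree at most one, $K_j(B/\M)$ is torsion for $j\ge2$ by (A5), so the hypothesis is satisfied.

In general, the hypothesis says that the cokernel of $K_j(B)\to K_j(B/\M)$ is a torsion group. This cokernel embeds into $K_{j-1}(B,\M)$, so it is $p$-primary by (A2). It is $p$-divisible by (A5). Since $T_pK_{j-1}(B,\M)=0$, it is zero. Consequently $K_n(B,\M)\to K_n(B)$ is injective. By the projection formula the transfer $K_n(B/\M)\to K_n(B)$ vanishes, so $K_n(B)\to K_n(\Frac A)$ is injective too.

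Let $n\ge1$, and let $x\in K_n(A)$ vanish in $K_n^\tp(A)$ and in $K_n(\Frac A)$. Then $x$ lifts to some $x'\in K_n(A,\m)$. After modifying $x'$ by the boundary of an element of $K_{n+1}(k)$, we may assume that it vanishes in $K_n^\tp(A,\m)$. It vanishes in $K_n(B,\M)$ by the previous paragraph. Theorem \ref{thm_relative} gives $x'=0$.
\end{proof}

\begin{remark}
Beilinson's conjecture that the rational $K$-groups of a field of characteristic $p$ are generated by symbols, for which see \cite{Geisser}, would imply that the hypothesis of the corollary always holds.
\end{remark}

\section{$K$-theoretic ad\`eles on arithmetic curves}\label{sec_adeles}
We recall the notation of \cite{Mor1}. For a one-dimensional local ring $A$, the group $\widehat K_n(\Frac A)$ is the pushout of $\widehat K_n(A)\leftarrow K_n(\widehat A)\to K_n(\Frac\widehat A)$. On a one-dimensional scheme $X$, the set of points of codimension $j$ is written $X^j$. The restricted product $\prod'$ is the colimit of the products in which all but finitely many factors are $\widehat K_n(\roi_{X,x})$.

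\begin{theorem}
Let $X$ be a one-dimensional scheme of finite type over $\Z$ which is reduced at its generic points of positive characteristic. Put
\[\mathbb A_n^0=\prod_{x\in X^1}\widehat K_n(\roi_{X,x})\oplus\prod_{y\in X^0}K_n(\roi_{X,y}),\qquad\mathbb A_n^1=\sideset{}{'}\prod_{x\in X^1}\widehat K_n(\Frac\roi_{X,x}).\]
Then the two-term complex $\mathbb A_n^0\to\mathbb A_n^1$ computes $H^*(X_{\rm Nis},\mathcal K_n)$, and there is a long exact sequence
\[\cdots\to K_n(X)\to\mathbb A_n^0\to\mathbb A_n^1\to K_{n-1}(X)\to\cdots.\]
\end{theorem}
\begin{proof}
These conclusions are proved in \cite[\S6.5]{Mor1}, on the assumption that $A=\widehat\roi_{X,x}$ satisfies the conjecture for every $x\in X^1$. Such a ring has finite residue field, and it satisfies condition (i) of theorem \ref{thm_finite} by excellence.

The closure of $X_\Q$ in $X$ is quasi-finite over $\Z$. By Zariski's main theorem, it is locally an open subscheme of the spectrum of a finite $\Z$-algebra $A_0$. So $A[1/p]$ is a direct factor, possibly zero, of $A_0\otimes\Q_p$. This is condition (ii), and theorem \ref{thm_finite} applies.
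\end{proof}

\appendix
\section{Results quoted from $K$-theory}

\paragraph{(A1) Local and global fields.}
Let $F/\Q_p$ have finite degree $d$. Then
\[K_{2i}(F;\widehat\Z)\cong\Z/w_i(F)\quad(i\ge1),\qquad K_{2i-1}(F;\widehat\Z)\cong H^1(F,\widehat\Z(i))\cong\Z/w_i(F)\oplus\Z_p^d\quad(i\ge2).\]
For $n\ge1$, the $\Z_p$-module $K_n(\roi_F;\Z_p)$ is finitely generated, of rank $d$ if $n$ is odd and of rank $0$ if $n$ is even. See \cite{HM03,RW} and \cite[\S VI.7]{Kbook}. The trace $K_n(\roi_F;\Z_p)\to TC_n(\roi_F;\Z_p)$ is an isomorphism for $n\ge0$ \cite{HM97}.

Let $R$ be a ring of $S$-integers, containing $1/p$, in a totally imaginary number field. Then the groups $K_n(R)$ are finitely generated, and $K_{2i-1}(R;\Z_p)\cong H^1(G_S,\Z_p(i))$ for $i\ge2$, compatibly with the local isomorphisms \cite[\S VI.8]{Kbook}.

\paragraph{(A2) Rigidity and continuity.}
If $(R,I)$ is a Henselian pair and the prime $\ell$ is invertible in $R$, then the groups $K_n(R,I)$ are uniquely $\ell$-divisible \cite{Gabber}. If $R$ is Noetherian and $I$-adically complete, and the Frobenius of $R/p$ is finite, then $K(R)\to\holim_rK(R/I^r)$ is an equivalence modulo $p$ \cite[Thm.~F]{CMM}.

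\paragraph{(A3) Nilpotent ideals.}
Let $N\subset R$ be a nilpotent ideal. Then $K_n(R,N)\otimes\Q\cong K_n(R\otimes\Q,N\otimes\Q)$ \cite{Goodwillie}. Also $K(R,N;\Z_p)\simeq TC(R,N;\Z_p)$ \cite{McCarthy}, so this spectrum is unchanged on tensoring $R$ and $N$ with $\Z_p$. If $p$ is nilpotent in $R$, then each group $K_n(R,N)$ is killed by a power of $p$ \cite[Thm.~A]{GH}.

\paragraph{(A4) Pro-excision.}
Let $R\to R'$ be a map of Noetherian rings which carries an ideal $I$ isomorphically onto an ideal of $R'$. Then $\{K_n(R,I^r)\}_r\to\{K_n(R',I^r)\}_r$ is an isomorphism of pro abelian groups \cite[Corol.~0.4]{Mor3}.

\paragraph{(A5) Characteristic $p$.}
Let $k$ be a field of characteristic $p$. The groups $K_n(k)$ have no $p$-torsion, and $K_n(k)/p$ is generated by symbols \cite{GL}. By Gersten's conjecture in equal characteristic, $K_n(k[[t]])$ embeds into $K_n(k((t)))$, so it has no $p$-torsion either. Every closed form in $\Omega_k^b$ which is fixed by the Cartier operator is a sum of forms $\dlog f_1\wedge\dots\wedge\dlog f_b$ \cite[Thm.~2.1]{BK}. If $k$ has transcendence degree at most one over $\F_p$, then $K_n(k)$ is torsion for $n\ge2$ \cite{Harder}.

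\paragraph{(A6) Cyclic homology.}
For rings $R$ which are Henselian along $p$, the spectra $K(R,pR;\Z_p)$ and $\Sigma HC(R;\Z_p)$ are joined by a natural zig-zag of maps, each of which induces an isogeny on every homotopy group \cite[Corol.~B and \S2]{AMMN}. This refines the main theorem of \cite{Bei}.

\end{document}
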